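\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\title{A capacitary bound for a Kakeya-type maximal operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\rea}{\mathbb{R}}
\newcommand{\com}{\mathbb{C}}
\newcommand{\qua}{\mathbb{H}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\lel}{\mathcal{L}}
\newcommand{\ka}{\mathcal{K}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Hom}{\mathrm{Hom}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $E\subset\rea^d$ have measure zero. We show that, in almost every direction, the lines which meet $E$ in positive length form a pluripolar set. This follows from a maximal operator bound in which no small scale appears. As a consequence we obtain a structure theorem for the families of $k$-planes which can be translated into a null set, and we show that $d-k+1$ is the least dimension of a smooth family which cannot.
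\end{abstract}

\maketitle

\section{Introduction}

Let $G(d,k)$ be the Grassmannian of $k$-dimensional subspaces of $\rea^d$. We call a family $\Gamma\subset G(d,k)$ \emph{Besicovitch} if some set of Lebesgue measure zero contains a translate of each of its members. The family of all lines is Besicovitch. The $(d,k)$ problem asks for a proof that $G(d,k)$ is not, when $k\geq 2$. This was shown by Marstrand \cite{ma} for $(d,k)=(3,2)$, by Falconer \cite{fa} for $k>\frac d2$, and by Bourgain \cite{bg} for $2^{k-1}+k\geq d$. Oberlin gave $L^p$ bounds for the associated maximal operator in \cite{ob1}, and reached the range $(1+\sqrt2)^{k-1}+k>d$ in \cite{ob2}. Bourgain and Oberlin start from a Kakeya maximal estimate at a scale $\delta$, and pay for its loss with the $L^2$ smoothing of the $x$-ray transform.

The available Kakeya estimates have since become much stronger. Wang and Zahl \cite{wz} proved the Kakeya set conjecture in $\rea^3$. OpenAI has announced a proof of the local smoothing conjecture in all dimensions, presented in \cite{wa}, and this implies the Kakeya maximal conjecture. Granting it, Bourgain's argument settles the $(d,k)$ problem. More generally, a conditional theorem of Li \cite{li}, which improves on \cite{fhk}, then shows that for $k\geq2$ a Besicovitch family has dimension at most $k(d-k-1)+1$. That number is attained by the planes lying in the product of a planar Besicovitch set with $\rea^{d-2}$. Certain submanifolds of $G(4,2)$ were studied by Rogers \cite{ro}.

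These results limit the size of a Besicovitch family, but they do not describe it, and they say nothing about smaller families. The general obstructions lie much lower. If $\dim\Gamma<d-k$ then the union of the planes of $\Gamma$ is already null, and by constructions of Sawyer \cite{sa} and Wisewell \cite{wi} every smooth family of dimension $d-k$ is Besicovitch.

A subset of $\com^m$ is \emph{pluripolar} if some plurisubharmonic function, not identically $-\infty$, equals $-\infty$ on it. We apply this term to subsets of a real vector space through its complexification. Algebraic hypersurfaces are pluripolar and sets of positive measure are not. There are also compact sets of dimension zero, and $C^\infty$ curves, which are not pluripolar. Our main result is the following.

\begin{thm}\label{structure}
Let $d\geq2$ and let $E\subset\rea^d$ be a Borel set of measure zero. For almost every $\xi\in\sph^{d-1}$ the following hold.
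\begin{enumerate}
\item[(i)] The set of $x\in\xi^\perp$ for which $x+\rea\xi$ meets $E$ in positive length is pluripolar.
\item[(ii)] Let $2\leq k<d$, and consider the planes $L\in G(d,k)$ which contain $\xi$ and have a translate meeting $E$ in positive $k$-dimensional measure. Their union is pluripolar.
\end{enumerate}
\end{thm}

For $d=2$, (i) concerns logarithmic capacity and follows from $L^2$ smoothing; Orponen \cite{or} treated planar families of positive dimension. In the product example above, the sets in (i) and (ii) contain hyperplanes. Part (ii) gives at once that $G(d,k)$ is not Besicovitch for $k\geq2$. It also applies to families as small as the two obstructions allow.

\begin{thm}\label{families}
Let $2\leq k<d$.
\begin{enumerate}
\item[(a)] There is a compact $\Gamma\subset G(d,k)$ of Hausdorff dimension $d-k$ which is not Besicovitch.
\item[(b)] The maps $S\in C^\infty([0,1]^{d-k+1},\Hom(\rea^k,\rea^{d-k}))$ for which the graphs of the $S(\theta)$ do not form a Besicovitch family are dense in the $C^\infty$ topology.
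\end{enumerate}
\end{thm}

Both theorems come from a maximal operator bound. Let $\lel$ be the class of plurisubharmonic functions $u\not\equiv-\infty$ on $\com^m$ with $u\leq\log^+|z|+O(1)$. For bounded $K\subset\com^m$ put
\[
V_K=\sup\{u\in\lel: u\leq0\text{ on }K\},\qquad \rho(K)=\sup_{|z|\leq1}V_K(z).
\]
Then $\rho(K)$ is finite exactly when $K$ is not pluripolar. For compact $K$, it is the least $M$ such that
\begin{equation}\label{remez}
\sup_{|z|\leq1}|P|\leq e^{M\deg P}\sup_K|P|\quad\text{for all polynomials }P.
\end{equation}
For $\xi\in\sph^{d-1}$ define
\[
\ka_Mf(\xi)=\sup_K\ \inf_{x\in K}\int_\rea f(x+t\xi)\,dt,
\]
where $K$ ranges over the subsets of $\xi^\perp\cap B(0,1)$ with $\rho(K)\leq M$.

\begin{thm}\label{maximal}
Let $d\geq2$, $M\geq1$, $\lambda>0$, and let $f\geq0$ be a Borel function supported in the unit ball of $\rea^d$. Then
\[
|\{\xi\in\sph^{d-1}:\ka_Mf(\xi)>\lambda\}|\lesssim M^{d-1}\lambda^{-d}\|f\|_{L^d(\rea^d)}^d .
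\]
\end{thm}

Here and below $|\cdot|$ is outer measure, and implicit constants depend only on $d$ unless we say otherwise. A real ball of radius $\delta$ has $\rho\leq\log\frac1\delta+O(1)$. So taking $K$ to be such a ball, and mollifying $f$, recovers the Kakeya maximal estimate. The function $\min(|x|^{-1},\delta^{-1})$ on the unit ball shows that the power of $M$ is sharp. The point of the theorem is that $K$ may be any set satisfying \eqref{remez}, may vary freely with $\xi$, and need not have any thickness.

The idea of attacking Kakeya-type problems with a determinant equation for the quaternionic Hessian belongs to OpenAI's work \cite{wa}. We use no result from that work. What we add is an argument in which three logarithmically divergent quantities are computed with their exact coefficients, so that they cancel.

\section{Preliminaries}

We use the following standard facts from pluripotential theory; see \cite{bt} and \cite[Chapters 3--5]{kl}. Pluripolarity is a local property, and is preserved by countable unions and by biholomorphic maps. Every pluripolar set lies in $\{u=-\infty\}$ for some $u\in\lel$. A product of non-pluripolar sets is not pluripolar. We have $V_K\leq\rho(K)+\log^+|z|$, so an affine map of bounded size and distortion changes $\rho$ by $O(1)$.

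Write $\ddb\psi$ for the matrix $(\partial^2\psi/\partial z_a\partial\bar z_b)$. If $\psi$ is smooth and plurisubharmonic on $\com^N$ and equals $\log|z|^2$ for $|z|\geq R$, then $\det\ddb\psi=0$ for $|z|\geq R$ and
\begin{equation}\label{mass}
\int_{\com^N}\det\ddb\psi=c_N:=\frac{\pi^N}{N!}.
\end{equation}
If $G\subset\com^m$ is bounded, open and nonempty, then $V_G\in\lel$ and $V_G\geq0$. Its Monge--Amp\`ere measure is supported in $\overline G$, has mass $2^{-m}c_m$, and is the weak limit of $\det\ddb V$ as $V$ runs through mollifications of $V_G$. If open sets $G_l$ increase to $G$, then
\begin{equation}\label{exhaust}
\rho(G_l)\to\rho(G).
\end{equation}
Indeed, the $V_{G_l}$ decrease to a member of $\lel$ which vanishes on $G$, and Dini's lemma for upper semicontinuous functions applies.

Next we turn to the quaternions. Write points of $\qua^N$ as $Z+W\jj$ with $Z,W\in\com^N$. For a smooth real function $u$, define a quadratic form at each point $q$ by
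\[
Q(u)(e)=\tfrac14\Delta_\tau\, u(q+e\tau)\big|_{\tau=0},\qquad e\in\qua^N,
\]
where $\Delta_\tau$ is the Laplacian on $\qua=\rea^4$. Up to normalization this is the quaternionic Hessian. It is hyperhermitian, that is, invariant under right multiplication of $e$ by unit quaternions. We call $u$ \emph{$\qua$-psh} if $Q(u)\geq0$. Such a function is subharmonic, and so is its restriction to each line $q+e\qua$.

Let $\det$ be the Moore determinant, a real polynomial of degree $N$ on hyperhermitian forms. Let $D$ be its polarization, so $D(A,\dots,A)=\det A$. We take the following from Alesker \cite{al1,al2}; for (Q3) see also \cite{zh}.

\begin{enumerate}
\item[(Q1)] If $A\geq0$, then $\det A$ is the fourth root of the determinant of $A$ as a real form. In particular $0\leq A<A'$ implies $\det A<\det A'$. Also $D\geq0$ on nonnegative forms. If $I_0(e)=|e_1|^2$, then $D(I_0,A,\dots,A)$ is $\frac1N$ times the determinant of the restriction of $A$ to $\{e_1=0\}$.
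\item[(Q2)] The integral $\int u_0D(Q(u_1),\dots,Q(u_N))$ is symmetric in the smooth functions $u_0,\dots,u_N$ when one of them has compact support.
\item[(Q3)] If $B\subset\qua^N$ is a Euclidean ball and $h\in C^\infty(\overline B)$ is positive, there is an $\qua$-psh $u\in C^\infty(\overline B)$ with $\det Q(u)=h$ and $u=0$ on $\partial B$.
\end{enumerate}

For $a,b\in\com^N$ and $t,\zeta\in\com$, the $W$ component of $(a+b\jj)(t+\zeta\jj)$ is $a\zeta+b\bar t$. So if $u$ depends only on $W$, then $Q(u)(a+b\jj)$ is the sum of the Levi form of $u$ at $a$ and at $b$. If such a $u$ is plurisubharmonic in $W$, it follows that
\begin{equation}\label{levi}
Q(u)\geq0,\qquad\det Q(u)=\det\ddb u.
\end{equation}

The next lemma is the quaternionic form of inequalities due to B{\l}ocki \cite{bl} and Cegrell \cite{ce}.

\begin{lem}\label{parts}
Let $B\subset\qua^N$ be a ball, and let $u,\phi\in C^\infty(\overline B)$ be $\qua$-psh and zero on $\partial B$. For every smooth $\chi\leq0$,
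\begin{equation}\label{parts1}
\int_B(-u)\,D(Q(\chi),Q(u),\dots,Q(u))\leq\int_B(-\chi)\det Q(u).
\end{equation}
Moreover
\begin{equation}\label{parts2}
\int_B(-u)\det Q(\phi)\leq\frac1{N+1}\int_B(-u)\det Q(u)+\frac N{N+1}\int_B(-\phi)\det Q(\phi).
\end{equation}
\end{lem}

\begin{proof}
Fix $u_2,\dots,u_N$, and write $D(Q(g),Q(u_2),\dots,Q(u_N))=\sum\mathsf M_{\alpha\beta}\partial_\alpha\partial_\beta g$ with $\mathsf M$ real and symmetric. By (Q2) this operator is formally self-adjoint, so it equals $\mathrm{div}(\mathsf M\nabla g)$. By (Q1), $\mathsf M\geq0$ when $u_2,\dots,u_N$ are $\qua$-psh.

Take $u_2=\dots=u_N=u$. The left side of \eqref{parts1} is $\int\nabla u\cdot\mathsf M\nabla\chi$. The right side is the same integral plus $\int_{\partial B}(-\chi)\,\mathbf n\cdot\mathsf M\nabla u$, where $\mathbf n$ is the outer normal. This boundary term is nonnegative, since $\nabla u$ is a nonnegative multiple of $\mathbf n$.

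On functions vanishing on $\partial B$, the form
\[
\Lambda(u_0,\dots,u_N)=\int_B(-u_0)D(Q(u_1),\dots,Q(u_N))=\int_B\nabla u_0\cdot\mathsf M\nabla u_1
\]
is symmetric. Let $e_l$ be its value on $l$ copies of $u$ and $N+1-l$ copies of $\phi$. Then $e_{l+1}-2e_l+e_{l-1}$ has the form $\int\nabla(u-\phi)\cdot\mathsf M\nabla(u-\phi)$ with $\mathsf M\geq0$. So $e_l$ is convex in $l$, and $e_1\leq\frac1{N+1}e_{N+1}+\frac N{N+1}e_0$. This is \eqref{parts2}.
\end{proof}

\section{A capacitary maximal operator bound}

In this section $m=d-1$. The main argument concerns complex lines. For $f$ on $\com\times\com^m$ and $x,v\in\com^m$ let
\[
Tf(x,v)=\int_\com f(t,x+tv)\,dt,
\]
where $dt$ is area measure. Fix a smooth $\eta:\com^m\to[0,1]$ which equals $1$ for $|x|\leq2$ and vanishes for $|x|\geq3$.

\begin{prop}\label{main}
Let $R\geq4$. Let $\psi(x,v)\geq0$ be smooth on $\com^m\times\com^m$, plurisubharmonic in $v$, and equal to $\log|v|^2$ for $|v|\geq R$. Put
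\[
d\nu=\eta(x)^m\det(\ddb_v\psi)\,dx\,dv .
\]
If $f\geq0$ is smooth and supported in $\{\frac12\leq|t|\leq2,\ |z|\leq4\}$, then
\[
\int_{|v|\leq2}Tf\,d\nu\lesssim\log R+\|f\|_{L^d(\com^d)}^d .
\]
\end{prop}

It is essential that the constant does not depend on the derivatives of $\psi$ or of $f$. We first explain how the proposition gives the maximal bound.

\begin{proof}[Proof of Theorem \ref{maximal}]
\emph{Step 1: exchanging position and direction.} By a finite covering and rotations, we may restrict $\xi$ to the directions of the vectors $(1,v)$, $|v|\leq\frac12$. After a dilation and a translation, $f$ is supported in the ball of radius $\frac1{10}$ about $(\frac56,0)$. The lines $(t,x+tv)$ which meet this ball have $|x|\leq1$. Using $x$ as the coordinate on $\xi^\perp$ changes $\rho$ by $O(1)$. The function $f'(t,y)=f(1/t,y/t)$ is supported where $1\leq t\leq\frac32$, has norm comparable to that of $f$, and satisfies
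\[
\int f'(t,v+tx)\,dt\approx\int f(t,x+tv)\,dt.
\]
After renaming the variables, it is enough to prove the following. Let $f\geq0$ be supported in $[1,\frac32]\times\rea^m$, and put
\[
K_x=\Big\{v\in\rea^m:|v|\leq1,\ \int f(t,x+tv)\,dt>\lambda\Big\},\quad
A=\{x\in B(0,1):\rho(K_x)\leq M\}.
\]
Then
\begin{equation}\label{nikodym}
|A|\lesssim M^{d-1}\lambda^{-d}\|f\|_d^d .
\end{equation}

\emph{Step 2: translations.} We claim it suffices to show that
\begin{equation}\label{large}
|A|\gtrsim1\quad\text{implies}\quad\lambda\lesssim M+\|f\|_d^d.
\end{equation}
Suppose $|A|>0$. By the usual random choice, applied to a measurable hull of $A$, there are $O(|A|^{-1})$ translates $A+y_l$ whose union meets $B(0,1)$ in outer measure $\gtrsim1$. Applying \eqref{large} to $\max_lf(t,y-y_l)$ gives $\lambda\lesssim M+|A|^{-1}\|f\|_d^d$. Now multiply $f$ and $\lambda$ by a common factor, so that $\lambda$ is a large constant multiple of $M$. This yields \eqref{nikodym}.

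\emph{Step 3: passage to $\com^d$.} Assume $|A|\gtrsim1$. Only the values of $f$ with $|y|\leq\frac52$ matter. At the cost of adding $1$ to $\|f\|_d^d$, we may replace $f$ by a lower semicontinuous majorant which vanishes outside $\{0.9<t<1.6,\ |y|<3\}$. Define
\[
\tilde f(t,z)=f(\mathrm{Re}\,t,\mathrm{Re}\,z)\,\chi_{\{|\mathrm{Im}\,t|<1/2,\ |\mathrm{Im}\,z|<2\}},
\]
and let $A'=A+iB(0,1)$. Then $T\tilde f(x,v)>\lambda$ for $x\in A'$ and $v\in K_{\mathrm{Re}\,x}$. Write $\tilde f$ as an increasing limit of smooth functions $f_l\geq0$, supported as in Proposition \ref{main}. The open sets
\[
G_l(x)=\{v\in\com^m:|v|<\tfrac32,\ Tf_l(x,v)>\lambda\}
\]
increase to a set containing $K_{\mathrm{Re}\,x}$. By \eqref{exhaust}, and continuity of outer measure from below, we can fix $l$ so that
\[
A''=\{x\in A':\rho(G_l(x))\leq M+1\}
\]
has $|A''|\gtrsim1$.

\emph{Step 4: choice of $\psi$.} Let $x_0\in A''$. Take a compact neighborhood $U$ of $\overline{G_l(x_0)}$, contained in $\{|v|<2\}$, on which $Tf_l(x_0,\cdot)>\lambda/2$. Then $Tf_l(x,\cdot)>\lambda/2$ on $U$ for all $x$ in a small ball about $x_0$. A sufficiently fine mollification $V$ of $V_{G_l(x_0)}$ satisfies
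\[
0\leq V\leq M+2+\log^+|v|,\qquad\int_U\det\ddb V\geq2^{-m-1}c_m .
\]
Let $\psi_{x_0}$ be a regularized maximum of $V+3$ and $\log|v|^2$, equal to the true maximum wherever the two differ by at least $1$. It is smooth, nonnegative and plurisubharmonic. It equals $V+3$ for $|v|\leq2$, and equals $\log|v|^2$ for $|v|\geq R:=e^{M+6}$.

By the Vitali covering lemma, finitely many of the small balls, say $B_1,\dots,B_p$, are disjoint, lie in $\{|x|\leq2\}$, and have total measure $\gtrsim1$. Let $\psi_1,\dots,\psi_p$ be the corresponding functions. Choose smooth $0\leq\chi_i\leq1$, supported in $B_i$ and equal to $1$ on $\frac12B_i$, and set
\[
\psi(x,v)=\sum_i\chi_i(x)\psi_i(v)+\Big(1-\sum_i\chi_i(x)\Big)\psi_1(v).
\]
This $\psi$ is admissible in Proposition \ref{main}, and $\int_{|v|\leq2}Tf_l\,d\nu\gtrsim\lambda$. So \eqref{large} follows.
\end{proof}

The proof of Proposition \ref{main} needs two lemmas. The first says that, near a logarithmic singularity along $\{W=0\}$, dependence on $Z$ can be absorbed by a bounded correction. Put
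\[
p_\eps=(|W|^2+\eps^2)^{1/4}.
\]

\begin{lem}\label{barrier}
Let $a\in C_c^\infty(\com^N)$ be nonnegative. Let $\Psi(Z,W)$ be smooth, plurisubharmonic in $W$, and equal to $\log|W|^2$ for $|W|\geq R\geq1$. Put
\[
\ell_\eps=\Psi(Z,W/\eps)+\log\eps^2 ,
\]
and let $P_\eps$ be $a(Z)$ times the form $Q(\ell_\eps)$ computed with $Z$ frozen. There is a constant $C_a$, depending only on $a$ and $N$, such that for all sufficiently small $\eps$
\[
-C_aQ(p_\eps)<Q(a\ell_\eps)-P_\eps<C_aQ(p_\eps)\qquad\text{where }|W|\leq30 .
\]
Also $P_\eps\geq0$ and $\det P_\eps=a^N\det\ddb_W\ell_\eps$.
\end{lem}

\begin{proof}
The last assertion is \eqref{levi}. The Levi form of $p_\eps$, and hence $Q(p_\eps)$, is at least $\frac1{16}(|W|^2+\eps^2)^{-3/4}$ times the identity. The difference $Q(a\ell_\eps)-P_\eps$ involves only those second derivatives of $a\ell_\eps$ which include a derivative in $Z$.

Where $R\eps\leq|W|\leq30$ we have $\ell_\eps=\log|W|^2$. There these derivatives are $O(|W|^{-1})$, with a constant depending only on $a$. Where $|W|\leq R\eps$ they are $O(\eps^{-1})$, with a constant depending also on $\Psi$. For small $\eps$ this is less than $(|W|^2+\eps^2)^{-3/4}$.
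\end{proof}

The second lemma converts a logarithmic singularity along $\com\subset\qua$ into a bound away from it. We write $\tau=t+\zeta\jj$ and
\[
k_s(t)=\frac1{|t|^2+s^2}=|s\jj-t|^{-2}.
\]

\begin{lem}\label{line}
Let $a\geq0$ be smooth on $\com$ and supported in $|t|\leq r/5$. Let $g_\eps\leq0$ be continuous and subharmonic on $\{|\tau|\leq r\}$. Suppose $g_\eps\leq a(t)\log\eps^2+O(1)$ on $\{|\zeta|=\eps\}$, uniformly as $\eps\to0$. Then for $0<s<r$,
\[
\liminf_{\eps\to0}\,(-g_\eps(s\jj))\geq\frac1\pi\int_\com a(t)\Big(k_s(t)-\frac{25}{16r^2}\Big)dt .
\]
\end{lem}

\begin{proof}
The function
\[
H(\tau)=-\frac1\pi\int_\com a(t')\Big(|\tau-t'|^{-2}-\frac{25}{16r^2}\Big)dt'
\]
is harmonic off $\{\zeta=0\}$ and nonnegative on $\{|\tau|=r\}$. Since $a$ is Lipschitz, $H=a(t)\log|\zeta|^2+O(1)$ on the ball, with a constant depending on $a$ and $r$. Fix $\beta>0$. For small $\eps$,
\[
g_\eps\leq H+\beta\log(r^2/|\zeta|^2)
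\]
on the boundary of $\{|\tau|<r,\ |\zeta|>\eps\}$. The right side is harmonic in this region, so the inequality holds at $s\jj$. Let $\eps\to0$ and then $\beta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Write points of $\qua^d=\qua\times\qua^m$ as $(\tau,q)$, with $\tau=t+\zeta\jj$ and $q=z+w\jj$. Thus $Z=(t,z)$ and $W=(\zeta,w)$. Let $B$ be the ball of radius $30$ about the origin.

The measure $\nu$ is supported in $\{|x|\leq3,\ |v|\leq R\}$. By \eqref{mass} it has mass $O(1)$, and
\[
J:=\int\eta(x)\,d\nu=c_m\int\eta^d
\]
is a constant depending only on $d$. Fix a smooth $\kappa:\com\to[0,1]$, equal to $1$ for $|t|\leq\frac12$ and to $0$ for $|t|\geq1$, and set
\[
F(t,z)=\kappa(Rt)\eta(z)+f(t,z).
\]
The two summands have disjoint supports. Let $0<s<1/R$, to be taken small depending on $\psi$. For $p=1$ and $p=d$,
\begin{equation}\label{logint}
\frac1\pi\int_\com\kappa(Rt)^pk_s(t)\,dt=\log\frac1{R^2s^2}+O(1).
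\end{equation}

\emph{Step 1: a potential with singularity $F\log|W|^2$.} Fix a smooth plurisubharmonic $\Psi(W)$ on $\com^d$ which equals $\log|W|^2$ for $|W|\geq2$. Let $\ell_\eps$ and $P_\eps$ be as in Lemma \ref{barrier}, with $a=F$. By (Q3) there is an $\qua$-psh $u_\eps\in C^\infty(\overline B)$ with
\[
\det Q(u_\eps)=\det P_\eps+\eps,\qquad u_\eps|_{\partial B}=0.
\]
In particular $u_\eps\leq0$. Let $U=F\ell_\eps-C_Fp_\eps$, with $\eps$ small. At an interior maximum of $u_\eps-U$ we would have $0\leq Q(u_\eps)\leq Q(U)<P_\eps$, and hence $\det Q(u_\eps)<\det P_\eps$. This is false, so the maximum is on $\partial B$. There $U$ is bounded independently of $\eps$, because $|W|\geq29$ at boundary points with $F\neq0$. Thus
\begin{equation}\label{upper}
u_\eps\leq F\ell_\eps+C(F)\quad\text{on }B,
\end{equation}
with $C(F)$ independent of $\eps$.

From now on we study the slice $\tau=s\jj$. Let $\mu$ be the image of $\nu$ under $(x,v)\mapsto x+sv\jj\in\qua^m$, and define
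\[
I_\eps=\int-u_\eps(s\jj,q)\,d\mu(q),\qquad
\mathcal E_\eps(\tau)=\int-u_\eps(\tau,q)\det Q_q(u_\eps)\,dq .
\]
Here $Q_q$ is the Hessian in the variable $q$, and the last integral is over the slice of $B$.

\emph{Step 2: a lower bound for $I_\eps$.} Let $\nu_1$ and $\nu_2$ be the restrictions of $\nu$ to $|v|\leq2$ and $|v|>2$. Put $r_1=10$, $r_2=10/R$, and
\[
g_{i,\eps}(\tau)=\int u_\eps(\tau,x+v\tau)\,d\nu_i(x,v),\qquad|\tau|\leq r_i.
\]
The points $(\tau,x+v\tau)$ stay in $B$ and run along quaternionic lines. So $g_{i,\eps}$ is nonpositive and subharmonic, and $I_\eps=-g_{1,\eps}(s\jj)-g_{2,\eps}(s\jj)$.

At these points $Z=(t,x+tv)$ and $W=(\zeta,\zeta v)$. When $|\zeta|=\eps$ we therefore have $\ell_\eps\leq\log\eps^2+C(R)$. By \eqref{upper}, Lemma \ref{line} applies to $g_{i,\eps}$ with
\[
a_1(t)=\int F(t,x+tv)\,d\nu_1,\qquad a_2(t)=\kappa(Rt)\int\eta(x+tv)\,d\nu_2 .
\]
The constants $C(F)$ and $C(R)$ do not appear in its conclusion. We have
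\[
|\eta(x+tv)-\eta(x)|\lesssim R|t|,\qquad\int_{|t|\leq1/R}R|t|\,k_s(t)\,dt\lesssim1,
\]
and $r_i^{-2}\int\kappa(Rt)\,dt\lesssim1$. On the support of $f$ we have $k_s-\frac1{64}\geq\frac16$. Together with \eqref{logint}, this gives
\begin{equation}\label{first}
\liminf_{\eps\to0}I_\eps\geq J\log\frac1{R^2s^2}+\frac1{6\pi}\int Tf\,d\nu_1-O(1).
\end{equation}

\emph{Step 3: the energy of the slice.} Apply \eqref{parts1} on $B$ with
\[
\chi(\tau)=-(|\tau-s\jj|^2+\delta^2)^{-1}.
\]
Here $Q(\chi)=\frac14(\Delta\chi)I_0$, so by (Q1)
\[
\frac1{4d}\int\Delta\chi(\tau)\,\mathcal E_\eps(\tau)\,d\tau\leq\int_B|\tau-s\jj|^{-2}\det Q(u_\eps).
\]
As $\delta\to0$, the function $\frac1{4\pi^2}\Delta\chi$ is an approximate identity at $s\jj$. Since $\mathcal E_\eps$ is bounded and continuous, the left side tends to $\frac{\pi^2}d\mathcal E_\eps(s\jj)$.

Now let $\eps\to0$. The function $\det\ddb\ell_\eps$ is supported in $|W|\leq2\eps$ and has integral $c_d$ in $W$. So the right side tends to $c_d\iint F^dk_s\,dt\,dz$. Since $d\,c_d=\pi c_m$, we get from \eqref{logint}
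\begin{equation}\label{second}
\limsup_{\eps\to0}\mathcal E_\eps(s\jj)\leq\frac{c_m}\pi\iint F^dk_s\,dt\,dz\leq J\log\frac1{R^2s^2}+O(1+\|f\|_d^d).
\end{equation}

\emph{Step 4: an upper bound for $I_\eps$.} Let $B'\subset\qua^m$ be the slice of $B$ at $\tau=s\jj$. Apply Lemma \ref{barrier} in $\qua^m$, with $a=\eta$, with $\Psi=\psi$, and with $s$ in place of $\eps$. This fixes how small $s$ must be; we also require $Rs\leq1$. Call the resulting objects $\ell'$ and $P'$, so that
\[
\ell'=\psi(z,w/s)+\log s^2,\qquad d\mu=\det P'\,dq.
\]
On the part of $\partial B'$ where $\eta\neq0$ we have $\ell'=\log|w|^2$. So there is a constant $C_0$, depending only on $d$, such that
\[
\Phi=\eta\ell'+C_\eta p_s-C_0
\]
is nonpositive on $\partial B'$. We have $Q(\Phi)>P'\geq0$ on $\overline{B'}$, and hence $\det Q(\Phi)>\det P'+\gamma$ for all small $\gamma>0$.

Use (Q3) to solve $\det Q(\phi)=\det P'+\gamma$ in $B'$, with $\phi$ $\qua$-psh and zero on the boundary. At an interior maximum of $\Phi-\phi$ we would have $0<Q(\Phi)\leq Q(\phi)$, which contradicts the inequality between their determinants. Thus $\phi\geq\Phi$. Since $\psi\geq0$, it follows that
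\[
-\phi\leq\eta\log\frac1{s^2}+C_0 .
\]
Apply \eqref{parts2} on $B'$ to $u_\eps(s\jj,\cdot)$ and $\phi$, and let $\gamma\to0$. We obtain
\begin{equation}\label{third}
I_\eps\leq\frac1d\,\mathcal E_\eps(s\jj)+\frac{d-1}d\Big(J\log\frac1{s^2}+O(1)\Big).
\end{equation}

\emph{Step 5: cancellation.} Combining \eqref{first}, \eqref{second} and \eqref{third},
\[
J\log\frac1{R^2s^2}+\frac1{6\pi}\int Tf\,d\nu_1
\leq\frac Jd\log\frac1{R^2s^2}+\frac{(d-1)J}d\log\frac1{s^2}+O(1+\|f\|_d^d).
\]
The terms involving $s$ cancel, and we are left with
\[
\frac1{6\pi}\int Tf\,d\nu_1\leq\frac{d-1}d\,J\log R^2+O(1+\|f\|_d^d). \qedhere
\]
\end{proof}

\section{From lines to planes}

To pass from part (i) of Theorem \ref{structure} to part (ii), we need to know that translating lines cannot make their union pluripolar. The proof below is a volume argument of the kind used to compare transfinite diameter with other capacities; see \cite{lt}.

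\begin{lem}\label{directions}
Let $C\subset\com^m$. If some pluripolar set contains a line $a(c)+\rea c$ for every $c\in C$, then $C$ is pluripolar.
\end{lem}

\begin{proof}
Suppose not. Since countable unions of pluripolar sets are pluripolar, we may assume that $|c|,|a(c)|\leq r$ on $C$. In this proof $A$ denotes constants depending only on $m$, $r$ and $\rho(C)$.

Choose $u\in\lel$ equal to $-\infty$ on the lines. For a large number $T$, let
\[
G=\{z:|z|<3r,\ u(z)<-T\},
\]
and exhaust $G$ by relatively compact open sets $G_l$. Let $C_l$ be the set of $c$ with $|c|<2r$ such that $G_l$ contains a translate of the segment $[-1,1]c$. These sets are open, and they increase to a set containing $C$. By \eqref{exhaust} we can fix $l$ with $\rho(C_l)\leq\rho(C)+1$. Put $K=\overline{G_l}$. Since $u+T\leq0$ on $K$, we have $\rho(K)\geq T+\sup_{|z|\leq1}u$. We will show that $\rho(K)\leq A$, which is a contradiction for large $T$.

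Let $\mathcal P_n$ be the space of polynomials of degree at most $n$, and let $D_n$ be its dimension. Write $\|P\|$ for the Euclidean norm of the coefficients and $\|P\|_K=\sup_K|P|$. On $\mathcal P_n$, $n\geq1$, the norm $\|P\|$ is within a factor $e^{An}$ of the suprema of $|P|$ on $\{|z|\leq1\}$ and on $\{|z|\leq3r\}$. Also $\|PP'\|\geq e^{-An}\|P\|\|P'\|$, by Gelfond's inequality.

Let $P\in\mathcal P_i$, and let $P_i$ be its homogeneous part of degree $i$. On a translate of $[-1,1]c$, the polynomial $P$ has leading coefficient $P_i(c)$. Chebyshev's inequality gives $|P_i(c)|\leq2^i\|P\|_K$ for $c\in C_l$. Hence
\begin{equation}\label{leading}
\|P_i\|\leq e^{Ai}\|P\|_K .
\end{equation}

Consider the convex body $\mathcal B=\{P\in\mathcal P_{2n}:\|P\|_K\leq1\}$. If two of its elements have the same homogeneous parts in degrees above $i$, then by \eqref{leading} their parts of degree $i$ differ by at most $2e^{Ai}$. Applying Fubini's theorem one degree at a time gives
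\[
\mathrm{vol}\,\mathcal B\leq e^{AnD_{2n}}.
\]
Now let $P\in\mathcal P_n$ with $\|P\|=1$, and write $\|P\|_K=e^{-hn}$. For $P'\in\mathcal P_n$ we have $\|PP'\|_K\leq e^{(A-h)n}\|PP'\|$. So $\mathcal B$ contains the ball of radius $e^{(h-A)n}$ in the subspace $P\mathcal P_n$. It also contains the ball of radius $e^{-An}$ in the orthogonal complement. By convexity,
\[
\mathrm{vol}\,\mathcal B\geq e^{2hnD_n-AnD_{2n}}.
\]
Since $D_{2n}\leq2^mD_n$, we conclude that $h\leq A$. By \eqref{remez}, this says that $\rho(K)\leq A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Apply Theorem \ref{maximal} to a dilate of $\chi_{E\cap B(0,n)}$, which has norm zero, and let $M\to\infty$. We see that for almost every $\xi$, and all positive integers $n$, the set of $x\in\xi^\perp$ for which $x+\rea\xi$ meets $E\cap B(0,n)$ in length greater than $1/n$ is pluripolar. Taking the union over $n$ gives (i).

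Fix a $\xi$ for which (i) holds. Let $u$ be a plurisubharmonic function on the complexification of $\xi^\perp$, not identically $-\infty$, which equals $-\infty$ on the set in (i). Suppose that $\xi\in L$ and that $a+L$ meets $E$ in positive measure, where $a\in\xi^\perp$. By Fubini's theorem, $u=-\infty$ on a subset of $a+(L\cap\xi^\perp)$ of positive $(k-1)$-dimensional measure. Such a subset is not pluripolar in the complexification of this flat, so $u=-\infty$ on all of $a+(L\cap\xi^\perp)$.

Lemma \ref{directions} now shows that the union $C$ of all these subspaces $L\cap\xi^\perp$ is pluripolar. The set in (ii) is $C+\rea\xi$, so it is pluripolar as well.
\end{proof}

\section{Small families of directions}

Put $r=d-k$, and identify a linear map $\rea^k\to\rea^r$ with its graph in $G(d,k)$. Let $e_1,e_2$ be the first two basis vectors of $\rea^k$. Theorem \ref{families} will follow from the next proposition.

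\begin{prop}\label{analytic}
Let $\Sigma(p,g)$ be a real analytic map from a neighborhood of $(p_0,g_0)\in\rea^r\times\rea^r$ to $\Hom(\rea^k,\rea^r)$. Suppose that at $(p_0,g_0)$ both $\partial_p(\Sigma e_1)$ and the derivative of $(p,g)\mapsto(\Sigma e_1,\Sigma e_2)$ are invertible. Then for every small neighborhood $U'$ of $p_0$ there is a neighborhood $U$ of $g_0$ with the following property. If $\mathcal G\subset U$ is not pluripolar, then $\Sigma(U'\times\mathcal G)$ is not Besicovitch.
\end{prop}

\begin{proof}
Let $(e,y)$ be close to $(e_1,\Sigma(p_0,g_0)e_1)$. By the implicit function theorem, the equation $\Sigma(p,g)e=y$ has an analytic solution $p=p(g)\in U'$, for $g$ in a fixed neighborhood of $g_0$. Each plane $\Sigma(p(g),g)$ contains the vector $(e,y)$. Consider the map
\[
(t,g)\mapsto(t,\Sigma(p(g),g)t),\qquad t\in\rea^k.
\]
When $(e,y)$ takes its central value, the second hypothesis says that this map has invertible derivative at $(e_2,g_0)$. After shrinking the neighborhoods, it therefore extends biholomorphically to a fixed complex neighborhood of $(e_2,g_0)$, for all $(e,y)$ under consideration.

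Take $U$ small. The image of the product of a small real ball about $e_2$ with $\mathcal G$ is then not pluripolar, and it lies in the union of the planes of the family which contain $(e,y)$. The directions of these vectors $(e,y)$ fill an open subset of $\sph^{d-1}$. By Theorem \ref{structure}(ii), no null set contains a translate of every plane of the family.
\end{proof}

We will use the Cantor set
\[
C_*=\Big\{\sum_{l\geq1}a_le^{-l^2}:a_l\in\{0,1\}\Big\}.
\]
It has box dimension zero. Two of its points whose digits first differ in place $l$ are at least $\frac12e^{-l^2}$ apart. So its natural measure has logarithmic energy $\lesssim\sum_l2^{-l}l^2<\infty$. Thus $C_*$ is not polar, and its Cartesian powers are not pluripolar.

Smooth non-pluripolar curves were first found by Diederich and Forn{\ae}ss \cite{df} in $\com^2$. We need one in every dimension.

\begin{lem}\label{curve}
There is a function $Y\in C_c^\infty(\rea,\rea^{r-1})$ whose graph over $[0,1]$ is not pluripolar in $\com^r$.
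\end{lem}

\begin{proof}
Let $b=2^{r+2}$. For digits $a_{il}\in\{0,1\}$, $1\leq i\leq r$, $l\geq1$, put
\[
\theta=\sum_lb^{-l}\sum_{i=1}^r2^ia_{il}\in[0,1].
\]
Two such points whose digits differ in one of the first $l$ places are at least $b^{-l}$ apart. Hence there is a smooth $h_l:\rea\to\rea^{r-1}$, supported in $[-1,2]$, with $h_l(\theta)=(a_{2l},\dots,a_{rl})$ at all these points and $\|h_l\|_{C^n}\lesssim_nb^{ln}$. The sum $Y=\sum_le^{-l^2}h_l$ is smooth.

Fix the digits with $i\geq2$. Then $Y(\theta)$ is a fixed point $y\in C_*^{r-1}$, while $\theta$ runs over a translate of $\{\sum_l2a_{1l}b^{-l}\}$. This set has positive dimension, so it is not polar. A plurisubharmonic function which equals $-\infty$ on the graph is therefore $-\infty$ on $\com\times\{y\}$ for every $y\in C_*^{r-1}$, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{families}]
For (a), let $\Sigma(p,g)$ be the matrix with columns $p,g,0,\dots,0$. Let $p$ run over a closed ball about $0$, and let $g$ run over a small dilate of $C_*^r$. The resulting family is compact and has Hausdorff dimension $r$. By Proposition \ref{analytic} it is not Besicovitch.

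For (b), write the parameter as $(p,\theta)\in[0,1]^r\times[0,1]$, and let $(p_0,\theta_0)$ be the center of the cube. It is enough to approximate a polynomial $S$. After a small linear perturbation, we may assume that at $(p_0,\theta_0)$ both $\partial_p(Se_1)$ and the derivative of $(p,\theta)\mapsto(Se_1,(Se_2)_1)$ are invertible.

For $g=(\theta,g')\in\rea\times\rea^{r-1}$, define $\Sigma(p,g)$ by adding the vector $(0,g')$ to the second column of $S(p,\theta)$. The hypotheses of Proposition \ref{analytic} hold at $g_0=(\theta_0,0)$. Set
\[
S'(p,\theta)=\Sigma\Big(p,\ \theta,\ \eps'Y\Big(\frac{\theta-\theta_0}\eps\Big)\Big).
\]
For small $\eps$ and $\eps'$, the set $\mathcal G=\{(\theta_0+\eps\theta,\eps'Y(\theta)):0\leq\theta\leq1\}$ lies in $U$. It is an affine image of the graph in Lemma \ref{curve}, so it is not pluripolar. The family given by $S'$ contains $\Sigma(U'\times\mathcal G)$, and so is not Besicovitch. With $\eps$ fixed, $S'\to S$ in $C^\infty$ as $\eps'\to0$.
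\end{proof}

\subsubsection*{Remark}
We do not claim a converse to Theorem \ref{structure}. Proposition \ref{analytic}, with $\mathcal G=U$, covers nondegenerate real analytic families of dimension $2(d-k)$. For a real analytic family of smaller dimension, the planes through a typical direction have pluripolar union. Our results do not decide whether such a family is Besicovitch when its dimension exceeds $d-k$.

\end{document}
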